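\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\tr}{tr}
\renewcommand\d{\,\textnormal{d}}

\begin{document}

\title{Primes in short intervals beyond the range of zero density estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the prime number theorem in short intervals. Until now its range has been dictated by zero density estimates for the Riemann zeta function, the best of which, due to Guth and Maynard, allows intervals of length $x^{17/30+\eps}$. We prove that it holds in all intervals of length $x^{19/35+\eps}$. The main input is a power saving in the mean square of a product of three zeta sums.
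\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between the prime number theorem in short intervals and zero density estimates for the Riemann zeta function. Every improvement of the exponent in the former has so far come from new information on the zeros. Our purpose is to reach intervals that are substantially shorter than the known zero density estimates allow.

To be more precise, let $N(\sigma,T)$ count the zeros $\beta+i\gamma$ of $\zeta(s)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$. If
\begin{equation}\label{eq:density}
N(\sigma,T)\ll_\eps T^{A(1-\sigma)+\eps}\quad\text{for all } \eps>0,\ \sigma\in[1/2,1],
\end{equation}
then the prime number theorem holds in $(x,x+y]$ for $y\geq x^{1-1/A+\eps}$. Huxley~\cite{Hux} obtained $A=12/5$, and so the exponent $7/12=0.5833\dots$. This was improved only by Guth and Maynard~\cite{GM}, who obtained $A=30/13$ and the exponent $17/30=0.5666\dots$. The density hypothesis $A=2$ would give $1/2$.

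Heath-Brown~\cite{HB82} showed that one can avoid the zeros by working with products of Dirichlet polynomials, but this led to the same exponent $7/12$. A theorem of Matom\"aki and Ter\"av\"ainen~\cite{MT24} helps to explain why: bounding the frequency of large values of the sums $\sum_{M<m\leq M'}m^{-1-it}$ is essentially equivalent to bounding $N(\sigma,T)$. Our main result shows that one can nevertheless go further with the primes.

\begin{theorem}[Primes in all short intervals]\label{th:main}
Let $\eps>0$, $A\geq 1$, $x\geq 3$ and $x^{19/35+\eps}\leq y\leq x$. Then
\[
\sum_{x<n\leq x+y}\Lambda(n)=y+O_{\eps,A}\left(\frac{y}{(\log x)^A}\right)
\quad\text{and}\quad
\sum_{x<n\leq x+y}\mu(n)\ll_{\eps,A}\frac{y}{(\log x)^A}.
\]
\end{theorem}

Here $19/35=0.5428\dots$ is the exponent that~\eqref{eq:density} would give with $A=35/16$. We do not prove such a zero density estimate.

The reason that we can do without it is the following. In the critical cases, a better density estimate requires us to beat the mean value theorem for Dirichlet polynomials by a specific power of $T$. For the primes it is enough to beat it by an arbitrarily small power, provided that we can do so in a wide range of lengths. The most important case is the next theorem. By a \emph{weight} we mean a real smooth function $w$, supported in a fixed compact subset of $(0,\infty)$, with $w^{(j)}\ll_j1$ for all $j$. A \emph{zeta sum} of length $M\geq1$ is a sum
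\[
Z(t)=\sum_m \frac{w(m/M)}{m^{1+it}}
\]
with $w$ a weight.

\begin{theorem}[Three zeta sums]\label{th:three}
For every $\eps>0$ there is $\delta>0$ such that the following holds. Let $Z_1,Z_2,Z_3$ be zeta sums whose lengths have product $X$, and let $X^\eps\leq T\leq X^{1-\eps}$. Then
\[
\int_T^{2T}|Z_1(t)Z_2(t)Z_3(t)|^2\d t\ll X^{-\delta}.
\]
\end{theorem}

The mean value theorem gives the bound $(\log X)^{O(1)}$. For three sums of equal length, the large value estimates of Huxley and of Guth and Maynard give a power saving only for $T\leq X^{5/6-\eps}$ and $T\leq X^{13/15-\eps}$, respectively. Our proof does not go through large value theorems. It uses additive characters, Poisson summation, and Deligne's bounds for exponential sums in many variables.

The earlier results closest to Theorem~\ref{th:main} concern the M\"obius function. Matom\"aki and Ter\"av\"ainen~\cite{MT23} proved cancellation for $\mu$ with exponent $11/20$, and Matom\"aki, Pandey, Pliego, Ter\"av\"ainen and Wang~\cite{MPPTW} recently lowered this to $19/35$. These works save $(\log x)^{1/3-\eps}$ by extracting a small prime factor from a typical integer, a device that is not available for the primes. For the primes, Heath-Brown~\cite{HB88} obtained upper and lower bounds within one percent of the expected size with exponent $11/20$, and Baker, Harman and Pintz~\cite{BHP} obtained a lower bound of the right order with exponent $0.525$.

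\begin{remark}
As in~\cite{MPPTW}, a product of five zeta sums of length $x^{1/5}$ prevents us from going below $19/35$.
\end{remark}

\section{Outline of the proof of Theorem~\ref{th:main}}

We reduce Theorem~\ref{th:main} to Theorem~\ref{th:three} and three lemmas, all of which are proved in later sections.

Each argument has a large parameter $P$, which is one of $T,N,X,K$. We write $f\la g$ if $f\ll_\eps P^\eps g$ for every $\eps>0$, and we call a quantity \emph{negligible} if it is $O_A(P^{-A})$ for every $A$. The letters $c$ and $\delta$ denote small positive constants. We write $e_q(x)=e(x/q)=e^{2\pi ix/q}$, and $m\sim M$ for $M<m\leq 2M$. The symbol $\E$ denotes an average, and $\sum^*$ a sum over reduced residues or primitive characters.

A \emph{M\"obius sum} of length $M$ is a sum $\sum_{m\in I}\mu(m)m^{-1-it}$ over an interval $I\subseteq[M,2M]$. Given $T$, we put $T_0=T^{1/20}$. A product of $O(1)$ zeta sums and M\"obius sums is \emph{admissible} if all its M\"obius sums have length at most $T^{1/100}$. Its length is the product of the lengths of its factors. Every factor is $O(1)$. The first step is standard.

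\begin{lemma}\label{le:reduction}
Suppose that for all $\eps\in(0,1/100)$ and $A\geq1$, every admissible product $F$ of length $\asymp T^{35/16+\eps}$ satisfies
\begin{equation}\label{eq:L1}
\int_{T_0}^T|F(t)|\d t\ll(\log T)^{-A}.
\end{equation}
Then Theorem~\ref{th:main} holds.
\end{lemma}

Next we record what we need from the known large value estimates. Trilinear estimates of the same nature as part (ii), based on the same input, are the source of the exponent $19/35$ in~\cite{MPPTW}.

\begin{lemma}\label{le:LV}
Let $\eps\in(0,1/100)$, and let $F$ be an admissible product of length $X$.
\begin{enumerate}[(i)]
\item Suppose that $T^{35/32+\eps}\leq X\leq T^3$, that $F$ contains a zeta sum of length at least $T^{1/100}$, and that $F$ has a subproduct of length in $[T^{0.01},T^{0.26}]$. Then $\int_{T_0}^T|F|^2\d t\ll T^{-\delta}$.
\item Suppose that $X\asymp T^{35/16+\eps}$ and $F=ABC$, where $A,B$ are subproducts of length at most $T$ and $C$ is a zeta sum of length at most $X^{1/5}$. Then $\int_{T_0}^T|F|\d t\ll T^{-\delta}$.
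\end{enumerate}
\end{lemma}

We also need a companion to Theorem~\ref{th:three} for products of four zeta sums.

\begin{lemma}\label{le:four}
For every $\eta>0$ there is $\delta>0$ such that the following holds. Let $Z_1,Z_2$ be zeta sums whose lengths have product $N$, and let $N^\eta\leq T\leq N^{2-\eta}$. Then
\[
\int_T^{2T}|Z_1(t)Z_2(t)|^4\d t\ll N^{-\delta}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main} assuming Theorem~\ref{th:three} and Lemmas~\ref{le:reduction}--\ref{le:four}]
We use the standard Lemmas~\ref{le:known} and~\ref{le:pointwise} below. We first show that every admissible $F$ of length in $[T^{35/32+\eps},T^3]$ satisfies
\begin{equation}\label{eq:L2}
\int_{T_0}^T|F(t)|^2\d t\ll_A(\log T)^{-A}.
\end{equation}
Call a factor \emph{short} if its length is at most $T^{1/100}$. If all factors are short, we bound the longest one by Lemma~\ref{le:pointwise}(i) or (ii). The others have total length at least $T$, so Lemma~\ref{le:known}(i) gives~\eqref{eq:L2}.

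Otherwise, by Lemma~\ref{le:LV}(i), we may assume that no subproduct has length in $[T^{0.01},T^{0.26}]$. Then the short factors have total length less than $T^{0.01}$, and we discard them. There remain zeta sums $Z_1,\dots,Z_k$, each longer than $T^{0.26}$, of total length at least $T^{1.08}$. If $k\leq2$, we use the fourth moment bound of Lemma~\ref{le:pointwise}(iii). If $k=3$, we use Theorem~\ref{th:three} on dyadic ranges of $t$. If $k\geq4$, we use $|F|^2\ll|Z_1Z_2|^4+|Z_3Z_4|^4$ and Lemma~\ref{le:four}. This proves~\eqref{eq:L2}.

Now let $F$ be admissible of length $X\asymp T^{35/16+\eps}$. We have to prove~\eqref{eq:L1}. If some subproduct has length in $[T,X/T]$, then $F=F_1F_2$, where $F_1$ has length at least $X^{1/2}$ and $F_2$ has length at least $T$. The Cauchy--Schwarz inequality,~\eqref{eq:L2} for $F_1$ and Lemma~\ref{le:known}(i) for $F_2$ give~\eqref{eq:L1}.

Suppose that there is no such subproduct. Call a factor \emph{long} if its length exceeds $X^{1/5}$. There are at most four long factors, and we divide them into two groups of at most two. One group has total length at most $X^{1/2}$, and hence less than $T$. Extend it to a maximal subproduct $A$ of length less than $T$.

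If some factor $C$ outside $A$ is not long, write $F=ABC$. By maximality $AC$ has length at least $T$, and hence greater than $X/T$. So $B$ has length less than $T$. Also $C$ is longer than $X/T^2$, so it is a zeta sum, and Lemma~\ref{le:LV}(ii) applies.

In the remaining case $F=AZ_1Z_2$, where each $Z_i$ is a zeta sum or is identically $1$. If the three lengths are $N,M_1,M_2$, then H\"older's inequality and Lemmas~\ref{le:known}(i) and~\ref{le:pointwise}(iii) give
\[
\int_{T_0}^T|F|\d t\la\Big(\frac TN\Big)^{1/2}\Big(\frac T{M_1^2}\Big)^{1/4}\Big(\frac T{M_2^2}\Big)^{1/4}=\frac T{X^{1/2}}\ll T^{-3/32}.\qedhere
\]
\end{proof}

We now describe the proof of Theorem~\ref{th:three}. If $f$ is the triple convolution of the weights, we must show that little of the $L^2$ mass of $\sum_n f(n)e(n\xi)$ lies in the range $\xi\asymp T/X$. At a fraction $\xi=a/q$ with $q$ close to $X^{1/2}$, Poisson summation leads to a sum of about $X^{1/2}$ Kloosterman sums $S(1,\pm\overline au;q)$, with coefficients that do not depend on $q$. Summing over all $a\bmod q$ gives back the trivial bound. The next lemma gains from the fact that $a$ is small, when the modulus has a small factor that varies.

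\begin{lemma}[A large sieve inequality with small numerators]\label{le:sieve}
For every $\eta>0$ there is $c\in(0,1/3)$ such that the following holds for all integers $K\geq8$. There is a set $\mathcal B\subseteq\mathbb N$, with $\#(\mathcal B\cap[1,V])\ll_\eta VK^{-c}$ for all $V\geq1$, such that
\[
\sum_{\substack{r\sim R\\ r\textnormal{ prime}}}\ \sum_{\substack{1\leq a\leq q/K^6\\(a,qr)=1}}\Big|\sum_{1\leq u\leq qR^2/K^4}\alpha(u)S(1,\pm\overline au;qr)\Big|^2\ll_\eta K^{-c}q^2R^3\|\alpha\|_2^2
\]
for all $q\leq K^{1/\eta}$ outside $\mathcal B$, all $R\geq K^3$ and all complex $\alpha(u)$.
\end{lemma}

Without the factor $K^{-c}$, this follows from the classical large sieve. To apply it, we need to approximate $\xi$ by many fractions whose denominators have such a factor. This is in the spirit of Jutila's circle method~\cite{Jut} and Munshi's use of factorable moduli~\cite{Mun}. However, we need a much smaller exceptional set than a second moment would give.

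\begin{lemma}\label{le:cover}
Fix $m\in\mathbb N$. Let $X$ be large, and put
\begin{equation}\label{eq:param}
K=\lfloor X^{1/(40m)}\rfloor,\qquad R=K^{20},\qquad L=K^{15/2}.
\end{equation}
For all but $\la X^{5/8}$ pairs of coprime positive integers $q_1,q_2\leq X^{1/2}$, there are $\gg L^2/\log X$ triples $(k,l,r)$ such that $k,l\sim L$ are coprime, $r\sim R$ is prime and $r\mid kq_1+lq_2$.
\end{lemma}

\section{Auxiliary results}

We begin with the known mean and large value estimates. A set of reals is \emph{one-spaced} if distinct elements differ by at least $1$.

\begin{lemma}\label{le:known}
Let $D(t)=\sum_{n\asymp N}a_nn^{-1-it}$, where $a_n$ is bounded by a fixed power of the divisor function and $1\leq N\leq T^{O(1)}$.
\begin{enumerate}[(i)]
\item We have $\int_{-T}^T|D(t)|^2\d t\ll(1+T/N)(\log T)^{O(1)}$.
\item If $|D|\geq V$ on a one-spaced set $\mathcal W\subseteq[0,T]$, then
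\[
\#\mathcal W\la V^{-2}\Big(1+\frac TN\Big)\quad\text{and}\quad
\#\mathcal W\la V^{-2}+V^{-4}\Big(\frac{T^{1/2}}N+\frac T{N^{8/5}}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the first bound in (ii) are the mean value theorem~\cite[Chapter 9]{IK}. The last bound follows from~\cite[Theorem 1.1]{GM} for $N\leq T^{5/6}$, and from its refinement by Chen, Gupta and Li~\cite[Theorem 1.1 with $q=1$]{CGL} for $N\geq T^{5/6}$. See also~\cite[Lemma 2.3]{MPPTW}.
\end{proof}

\begin{lemma}\label{le:pointwise}
Let $\eta>0$ and $A\geq1$.
\begin{enumerate}[(i)]
\item A zeta sum of length $M$ is $\ll(1+|t|)^{-1}+M^{-c}$ for $|t|\leq M^A$, where $c=c(A)>0$.
\item A M\"obius sum of length in $[T^\eta,T]$ is $\ll(\log T)^{-A}$ for $|t|\leq T$.
\item If $w$ is a weight, $1\leq M\leq T^A$ and $\xi$ is a rational number with denominator $Q$, then
\[
\int_{T^\eta\leq|t|\leq T}\Big|\sum_m\frac{w(m/M)e(\xi m)}{m^{1+it}}\Big|^4\d t\la Q^{O(1)}\frac T{M^2}.
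\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Poisson summation for $|t|\leq M^{1/2}$, and from van der Corput's estimates otherwise. Part (ii) follows from Perron's formula and the Vinogradov--Korobov zero-free region. For both see~\cite[Chapter 8]{IK}. For (iii), split according to $(m,Q)$, expand in Dirichlet characters, apply Mellin inversion and move to the critical line. The polar terms are negligible, and we conclude by the fourth moment bound for Dirichlet $L$-functions~\cite[Theorem 10.1]{Mon}.
\end{proof}

The next lemma is Young's large sieve for rationals~\cite[Theorem 1.3]{You}.

\begin{lemma}\label{le:young}
If $\alpha_{a,b}$ is supported on pairs of coprime positive integers with $ab\leq N$, then
\[
\sum_{d\leq D}\ \sums_{\chi\bmod d}\Big|\sum_{a,b}\alpha_{a,b}\chi(a)\overline\chi(b)\Big|^2\ll_\eps(D^2+N)^{1+\eps}\sum_{a,b}|\alpha_{a,b}|^2.
\]
\end{lemma}

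We pass between additive and multiplicative characters as follows.

\begin{lemma}\label{le:transfer}
Let $c_n\ll X$ be supported on $n\asymp X$, and let $\eps>0$ and $1\leq B\leq X$. Then
\begin{equation}\label{eq:AtoM}
\int_{|\xi|\leq B/X}\Big|\sum_nc_ne(n\xi)\Big|^2\d\xi\ll\frac1X\int_{|t|\leq BX^\eps}\Big|\sum_nc_nn^{it}\Big|^2\d t+X^{-10}.
\end{equation}
If $B\geq X^\eps$, then also
\begin{equation}\label{eq:MtoA}
\int_B^{2B}\Big|\sum_nc_nn^{it}\Big|^2\d t\ll X\int_{\xi\asymp B/X}\Big|\sum_nc_ne(n\xi)\Big|^2\d\xi+X^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
We use duality. Let $w$ be a weight with $w(n/X)=1$ whenever $c_n\neq0$, and let $\gamma$ have $L^2$ norm $1$ on the range of integration on the left.

For~\eqref{eq:AtoM}, put $h(x)=w(x/X)\int\gamma(\xi)e(x\xi)\d\xi$ and write $h(x)=\int\tilde h(t)x^{it}\d t$. Plancherel's theorem gives $\|\tilde h\|_2^2\ll1/X$. By partial integration, the range $|t|>BX^\eps$ contributes negligibly. Now apply the Cauchy--Schwarz inequality to $\sum_nc_nh(n)=\int\tilde h(t)\sum_nc_nn^{it}\d t$.

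For~\eqref{eq:MtoA}, take $h(x)=w(x/X)\int\gamma(t)x^{it}\d t$. Then $\|h\|_2^2\ll X$, and the Fourier transform of $h$ is negligible, with rapid decay, outside $\xi\asymp B/X$. We conclude in the same way.
\end{proof}

The last lemma is a variant of Pisier's inequality for $p$-orthogonal sums~\cite{Pis}, and the use of M\"obius inversion in its proof is his. For a matrix, $\|\cdot\|_n$ is the Schatten norm.

\begin{lemma}\label{le:pisier}
Let $n$ be even, and let $\mathcal D$ be the average of Hermitian $d\times d$ matrices $D_1,\dots,D_J$ of operator norm at most $1$. Then
\[
\|\mathcal D\|_n^n\ll_nJ^{-n}\Big|\sum_{j_1,\dots,j_n\textnormal{ distinct}}\tr(D_{j_1}\cdots D_{j_n})\Big|+dJ^{-n/2}.
\]
\end{lemma}

\begin{proof}
For a partition $\pi$ of $\{1,\dots,n\}$, let $\Sigma_\pi$ be $J^{-n}$ times the sum of the traces over the tuples that are constant on each block. By M\"obius inversion, $J^{-n}$ times the sum over distinct indices equals $\tr\mathcal D^n$ plus a combination, with coefficients $O_n(1)$, of those $\Sigma_\pi$ for which $\pi$ has $s\leq n-2$ singletons.

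Put $x=\|\mathcal D\|_n$ and $y=d^{1/n}J^{-1/2}$. The singletons produce $s$ factors $J\mathcal D$, and the other indices take at most $J^{(n-s)/2}$ values. H\"older's inequality for Schatten norms therefore gives $|\Sigma_\pi|\leq x^sy^{n-s}$. So either $x\ll_ny$, or these terms contribute at most $x^n/2$. The claim follows.
\end{proof}

\section{From primes to Dirichlet polynomials --- proof of Lemma~\ref{le:reduction}}

\begin{proof}[Proof of Lemma~\ref{le:reduction}]
Theorem~\ref{th:main} is known for $y\geq y_1\coloneqq x^{3/4}$, see~\cite{Hux,Ram}. Let $x^{19/35+\eta}\leq y\leq y_1$. Define $T$ by $x=T^{35/16+\eps}$, with $\eps$ so small that $T\geq x^{1+\eta/2}/y$.

We apply Heath-Brown's identity of order $300$ to $\Lambda$ or $\mu$ (see~\cite[Section 13.3]{IK}). We split the M\"obius variables dyadically, and the other variables by a smooth dyadic partition of unity. On $[x,2x]$, this writes our function as a linear combination, with coefficients $O(\log x)$, of $(\log x)^{O(1)}$ sequences $c_n$ such that $F(t)=\sum_nc_nn^{-1-it}$ is admissible of length $\asymp x$. It suffices to show that the averages of each $c_n$ over $(x,x+y]$ and $(x,x+y_1]$ differ by $O((\log x)^{-A})$.

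Let $\phi$ equal $1$ on $[0,1]$, vanish at distance more than $x^{-\eta/4}$ from this interval, and satisfy $\phi^{(j)}\ll_jx^{j\eta/4}$. For $h\in\{y,y_1\}$, Mellin inversion gives
\[
\frac1h\sum_{x<n\leq x+h}c_n=\frac1{2\pi}\int F(t)\phi_h(t)\d t+O(x^{-\eta/5}),\qquad\phi_h(t)=\int\phi(u)(x+hu)^{it}\d u.
\]
Here $\phi_h\ll1$, and the range $|t|>T$ contributes negligibly. Since $\phi_y(t)-\phi_{y_1}(t)\ll|t|x^{-1/4}$, the range $|t|\leq T_0$ contributes $O(x^{-1/5})$ to the difference of the two averages. As $|F|$ is even, the rest is bounded by~\eqref{eq:L1}.
\end{proof}

\section{From large values to mean values --- proof of Lemma~\ref{le:LV}}

\begin{proof}[Proof of Lemma~\ref{le:LV}]
In part (i) write $F=BC$, where $C$ is the given subproduct. Suppose that one of the two claims fails for every $\delta$, so that the integral is at least $T^{-o(1)}$ along a sequence $T\to\infty$. After dyadic pigeonholing and passing to a subsequence, we have a one-spaced set of $T^{w+o(1)}$ points of $[T_0,T]$ such that each named factor $D$ has length $T^{\mu_D+o(1)}$ and satisfies $|D|^2=T^{-s_D+o(1)}$ on this set. Here $s_D\geq0$, and
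\[
s_B+s_C\leq w\quad\text{in case (i)},\qquad s_A+s_B+s_C\leq2w\quad\text{in case (ii)}.
\]
We use the same notation for powers of $C$, and we put
\[
e_D=w-s_D,\qquad\sigma_D=1-\mu_D-e_D.
\]
The first bound in Lemma~\ref{le:known}(ii) says that
\begin{equation}\label{eq:ruleA}
e_D\leq\max(0,1-\mu_D).
\end{equation}
In particular $\sigma_D\geq0$ if $e_D>0$ or $\mu_D\leq1$. If $e_D>0$, the second bound gives $w\geq\min(\frac12+e_D-\sigma_D,\frac35+\frac25e_D-\frac85\sigma_D)$. Hence
\begin{equation}\label{eq:ruleB}
w\geq\tfrac12+\min(e_D,\tfrac16)-\tfrac85\sigma_D\qquad\text{if }e_D>0.
\end{equation}
We abbreviate $s=s_C$ and $\mu=\mu_C$.

\medskip
\textbf{Part (i).} Put $\tau=\mu_B+\mu-1>3/32$ and $\sigma=\mu-s-\tau$. By Lemma~\ref{le:pointwise}(i) we have $w\geq s_B+s>0$. So~\eqref{eq:ruleA} for a high power of $C$ shows that $s>0$. As $e_B\geq s$, we get $0\leq\sigma_B\leq\sigma$. Also $s+\sigma<0.26-3/32<1/6$. Thus~\eqref{eq:ruleB} for $B$ gives
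\begin{equation}\label{eq:wlow1}
w\geq\tfrac12+s-\tfrac85\sigma.
\end{equation}
If $\mu\geq1/4$, then~\eqref{eq:ruleA} for $C^4$ gives $w\leq4s$. Hence $3s+\frac85\sigma\geq\frac12$, which is impossible.

If $\mu<1/4$, let $k=\lfloor1/\mu\rfloor\geq4$. Then~\eqref{eq:ruleA} for $C^k$ and $C^{k+1}$ gives $w\leq1-k(\tau+\sigma)$ and $w\leq(k+1)s$. By~\eqref{eq:wlow1}, the first of these implies $s\leq\frac12-k\tau-(k-\frac85)\sigma$. The second then leads to the contradiction
\[
\tfrac12\leq ks+\tfrac85\sigma\leq k\big(\tfrac12-k\tau\big)<k\big(\tfrac12-\tfrac{3k}{32}\big)\leq\tfrac12.
\]

\textbf{Part (ii).} Put $\tau=3/16+\eps$ and $\sigma=\mu-s-\tau$. Since $\mu_A+\mu_B+\mu=2+\tau$ and $\mu_A,\mu_B\leq1$, we have $\mu\geq\tau$, so $s>0$ by Lemma~\ref{le:pointwise}(i). From $e_A+e_B\geq s$ we get $\sigma_A+\sigma_B\leq\sigma$, where $\sigma_A,\sigma_B\geq0$. We may assume that $e_A\geq s/2$. As $\mu\leq(2+\tau)/5$, we can write $s+\sigma=\frac14-\kappa$ with $\kappa>0$. Now~\eqref{eq:ruleB} for $A$ gives
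\begin{equation}\label{eq:wlow2}
w\geq\tfrac12+\tfrac s2-\tfrac85\sigma=\tfrac58-\tfrac\kappa2-\tfrac{21}{10}\sigma.
\end{equation}
If $\mu\leq1/3$, then~\eqref{eq:ruleA} for $C^3$ gives $w\leq1-3(\tau+\sigma)$, contradicting~\eqref{eq:wlow2}. So $\mu>1/3$, and $\kappa<\tau-\frac1{12}<\frac18$.

Let $D=C^2$. By the definition of $\sigma_D$,
\begin{equation}\label{eq:wup}
w=1-2\tau-2\sigma-\sigma_D<\tfrac58-2\sigma-\sigma_D.
\end{equation}
Comparing with~\eqref{eq:wlow2}, we find
\begin{equation}\label{eq:sigmaD}
\sigma_D<\tfrac\kappa2+\tfrac\sigma{10}.
\end{equation}
Moreover $e_D=w-2s=w-\frac12+2\kappa+2\sigma$ is positive by~\eqref{eq:wlow2}, so~\eqref{eq:ruleB} applies to $D$. If $e_D\leq\frac16$, it gives $\frac85\sigma_D\geq2\kappa+2\sigma$. If $e_D>\frac16$, it gives, with~\eqref{eq:wup}, that $\frac35\sigma_D>\frac1{24}+2\sigma$. Since $0<\kappa<\frac18$, both conclusions contradict~\eqref{eq:sigmaD}.
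\end{proof}

\section{Amplification --- proof of Lemma~\ref{le:four}}

We use the amplifier and the passage to the complementary divisor of Duke, Friedlander and Iwaniec~\cite{DFI}. These create two short multiplicative variables, which provide the cancellation. Products of the shape~\eqref{eq:G} below also occur in~\cite{GM}, where they are estimated in absolute value. In this section $w$ and $w_1$ denote non-negative weights that equal $1$ on sufficiently large fixed intervals.

\begin{proof}[Proof of Lemma~\ref{le:four}]
Write $B(t)=Z_1(t)Z_2(t)=\sum_{n\asymp N}\beta(n)n^{-1-it}$. We have $B(t)\ll N^{-c}$ for $t\asymp T$ by Lemma~\ref{le:pointwise}(i). If $T\leq N$, the claim now follows from Lemma~\ref{le:known}(i). So assume that $H\coloneqq N^2/T$ lies in $[N^\eta,N]$.

\medskip
\textbf{Step 1: A bounded dual function.} Split
\[
|B(t)|^2=\sum_{a,b}\frac{\beta(a)\beta(b)}{ab}\Big(\frac ba\Big)^{it}=B_1(t)+B_2(t)
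\]
according as $(a,b)\leq H$ or $(a,b)>H$. Clearly $B_2\la1/H$. The reduced fractions occurring in $B_2$ have denominators $q\ll N/H$, so they are $\gg1/T$ apart, and they have coefficients $\la1/(qN)$. Hence $\int_{t\asymp T}|B_2|^2\d t\la1/H$. It is therefore enough to obtain a power saving for
\[
\int w(t/T)|B|^2B_1\d t=\sum_{a,b}\frac{\beta(a)\beta(b)}{ab}g(b/a),\qquad\text{where }g(y)=\int w(t/T)B_1(t)y^{it}\d t.
\]
An interval of length $1/T$ contains $b/a$ for $O(1+H/d^2)$ pairs $a,b\asymp N$ with $(a,b)=d$. Summing over $d\leq H$, we see that $g^{(j)}(y)\la T^j$ for $y\asymp1$ and each $j\geq0$.

Put $g_1=w_1g$, and write $g_1(y)=\int\hat g_1(t)y^{it}\d t$. Then $\hat g_1$ is negligible and decays rapidly outside $|t|\ll T$, and
\begin{equation}\label{eq:g1}
\|g_1\|_\infty\la1,\qquad\|\hat g_1\|_2\la1,\qquad\|\hat g_1\|_\infty\ll N^{-c}.
\end{equation}

\textbf{Step 2: The amplifier.} Let $\alpha(a)=N\beta(a)/a\la1$. By the Cauchy--Schwarz inequality, it suffices to obtain a power saving for
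\[
\Sigma=N^{-3}\sum_bw(b/N)\Big|\sum_a\alpha(a)g(b/a)\Big|^2.
\]
Let $K$ be a sufficiently small power of $N$, and let $k,l\sim K$ run over primes. We introduce an average over $k$ inside the absolute value, group the pairs $(k,a)$ according to $ka\bmod b$, and apply the Cauchy--Schwarz inequality. This gives
\[
\Sigma\la\frac1{N^2K^2}\sum_{k,l}\sum_{a,a'}\alpha(a)\alpha(a')\sum_{b\mid ka-la'}w(b/N)g(b/a)\overline{g(b/a')}.
\]
The terms with $k=l$ or $ka=la'$ contribute $\la1/K$. In the others we may assume by symmetry that $ka>la'$, so that $b=(ka-la')/q$ with $1\leq q\ll K$.

We insert the factor $w_1(b/a)w_1(b/a')=1$, and remove $w(b/N)$ by Mellin inversion. Apart from a negligible error, this introduces a factor $(a'/N)^{is}(b/a')^{is}$ with $|s|\leq K$. Put $g_2(y)=w_1(y)y^{is}\overline{g(y)}$, extend $g_1$ and $g_2$ by zero to $y\leq0$, and let
\begin{equation}\label{eq:G}
G_{k,l,q}(y)=g_1\Big(\frac{ky-l}{qy}\Big)g_2\Big(\frac{ky-l}q\Big).
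\end{equation}
By the Cauchy--Schwarz inequality again, it suffices to obtain a power saving for
\[
\Sigma'=N^{-2}\sum_{a,a'}w(a/N)w(a'/N)\Big|K^{-2}\sum_{k\neq l}\sum_{\substack{q\ll K\\q\mid ka-la'}}G_{k,l,q}(a/a')\Big|^2.
\]

\textbf{Step 3: Removing the divisibility condition.} The expression inside the absolute value equals $\sum_\xi c_\xi(a/a')e(\xi_1a+\xi_2a')$, where $\xi=(\xi_1,\xi_2)\in(\mathbb Q/\Z)^2$ and
\[
c_\xi(y)=K^{-2}\sum_{k\neq l}\sum_{q\ll K}\frac{G_{k,l,q}(y)}q\mathbf 1_{\xi\in\langle(k,-l)/q\rangle}.
\]
We claim that if $\Phi$ is supported on $y\asymp1$ with $\Phi^{(j)}\la(TK)^j$, and $\xi$ has order $O(K^2)$, then
\begin{multline}\label{eq:equi}
N^{-2}\sum_{a,a'}w(a/N)w(a'/N)e(\xi_1a+\xi_2a')\Phi(a/a')\\
=\mathbf 1_{\xi=0}\iint w(x)w(x')\Phi(x/x')\d x\d x'+O(K^{O(1)}H^{-1/2}).
\end{multline}
Indeed, write $\Phi(y)=\int\hat\Phi(t)y^{it}\d t$, which separates $a$ and $a'$. The range $|t|\leq N^{1/2}$ gives the main term by Poisson summation, and the range $|t|>TK^2$ is negligible. In between, we use H\"older's inequality, $\|\hat\Phi\|_2\la1$ and Lemma~\ref{le:pointwise}(iii).

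Since $K$ is small enough, expanding the square and using~\eqref{eq:equi} gives
\[
\Sigma'\ll\sum_\xi\int_{y\asymp1}|c_\xi(y)|^2\d y+\frac1K.
\]
Let $\xi$ have order $d\ll K$. As $(k,l)=1$, the condition in $c_\xi$ says that $d\mid q$ and that $(k,-l)/d$ generates $\langle\xi\rangle$. The latter confines $(k,l)$ to at most $d$ residue classes modulo $d$. Hence $c_\xi\la d^{-2}$, and the $\xi$ of order greater than $D$ contribute $\la1/D$. There are at most $D^3$ other $\xi$. Taking $D$ to be a small power of $N$, we see that it suffices to prove $\int_{y\asymp1}|c_\xi|\d y\ll N^{-c}$ uniformly in $\xi$.

\medskip
\textbf{Step 4: Cancellation.} We fix $l$ and restrict to $q\sim Q\ll K$. From now on $k$ runs over integers. It is enough to obtain a power saving for
\[
I=\frac1{KQ}\sum_{k\sim K}\int_{y\asymp1}\Big|\sum_{q\sim Q}v_qG_{k,l,q}(y)\Big|\d y
\]
whenever $|v_q|\leq1$. Substitute $z=ky-l$, and put $x=z/(z+l)$. Then $G_{k,l,q}(y)=g_1(xk/q)g_2(z/q)$, which vanishes unless $z\asymp Q$. So $I\la Q/K$, and we may assume that $Q\geq K^{1/2}$.

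For fixed $z$, we apply the Cauchy--Schwarz inequality in $k$, expand the square, and apply it again in the two copies of $q$. Since $\textnormal{d}z/K\ll\textnormal{d}x/x$, H\"older's inequality gives
\[
I^4\la\frac1{Q^2}\sum_{q,q'}w(q/Q)w(q'/Q)\int_0^\infty\Big|\frac1K\sum_kw(k/K)g_1(xk/q)\overline{g_1(xk/q')}\Big|^2\frac{\textnormal{d}x}x.
\]
Up to a factor of modulus $1$, the Mellin transform of $g_1(x/q)\overline{g_1(x/q')}$ is
\[
\Gamma_{q,q'}(u)=\int h_u(t)(q'/q)^{it}\d t,\qquad\text{where }h_u(t)=\hat g_1(t)\overline{\hat g_1(t-u)}.
\]
We have $\|\Gamma_{q,q'}\|_2\la1$. So Plancherel's theorem and Lemma~\ref{le:pointwise}(i) for the sum over $k$ give
\[
I^4\la K^{-c}+\sup_u\frac1{Q^2}\sum_{q,q'}w(q/Q)w(q'/Q)|\Gamma_{q,q'}(u)|^2.
\]
We expand the square and apply Lemma~\ref{le:pointwise}(i) to the sums over $q$ and $q'$. The last average is then
\[
\ll\iint|h_u(t)h_u(t')|\big((1+|t-t'|)^{-2}+K^{-c}\big)\d t\d t'\ll\|h_u\|_\infty\|h_u\|_1+K^{-c}\|h_u\|_1^2,
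\]
up to a negligible error. By~\eqref{eq:g1} this is $O(N^{-c})$, as required.
\end{proof}

\section{A complete exponential sum}\label{se:trace}

The next three sections prove Lemma~\ref{le:sieve}. Let $q$ be squarefree, let $\PP_q=\prod_{p\mid q}\PP^1(\mathbb F_p)$, and fix a unit $\gamma$ modulo $q$. For $j\in\Z$ and $(a,q)=1$, define $v_{j,a}\in\ell^2(\PP_q)$ by
\[
v_{j,a}(z)=q^{-1/2}e_q\Big(\frac{\gamma\overline a}{z-j}\Big)
\]
if $z\neq j$ modulo every $p\mid q$, and by $v_{j,a}(z)=0$ otherwise. Here $1/\infty=0$. The map $z\mapsto1/(z-j)$ is a bijection from the support of $v_{j,a}$ to $\Z/q\Z$, so for fixed $j$ these vectors are orthonormal. Put
\[
E_{j,h}=\sums_{a\bmod q}e_q(ha)\,v_{j,a}v_{j,a}^*.
\]

\begin{lemma}\label{le:trace}
Let $n\geq2$, let $j_1,\dots,j_n$ be distinct integers and let $h_1,\dots,h_n$ be non-zero integers. Put $\Delta(\mathbf j,\mathbf h)=\prod_ih_i\prod_{i<i'}(j_i-j_{i'})$. Then, for some $C_n$ depending only on $n$,
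\[
|\tr(E_{j_1,h_1}\cdots E_{j_n,h_n})|\leq C_n^{\omega(q)}\,(q,\Delta(\mathbf j,\mathbf h)).
\]
\end{lemma}

It is essential that this holds for all non-zero $h_i$, and not only for generic ones. We use four facts from $\ell$-adic cohomology. Let $p$ be odd, let $\psi$ be a non-trivial additive character of $\mathbb F_p$, and let $\mathcal L_\psi$ be the Artin--Schreier sheaf. All cohomology is geometric.

\begin{enumerate}[(F1)]
\item The direct image with compact supports of $\mathcal L_\psi(a+x/a)$ along $a\in\Gm$ is a single sheaf $\mathcal K$ on $\mathbb A^1$, placed in degree $1$. It is lisse on $\Gm$ and has unipotent monodromy at $0$. Near $\infty$, it is the direct image under $t\mapsto t^2$ of $\mathcal L_\psi(2t)$ twisted by a tame sheaf of rank one~\cite[Theorem 4.1.1 and Section 10.4]{Katz88}.
\item A constructible sheaf on $V\times S$ that is pulled back from $V$ is locally acyclic over $S$. If $V$ is proper, the higher direct images on $S$ of a locally acyclic sheaf are lisse~\cite[Th.\ finitude, Corollaire 2.16 and Appendice]{SGA}.
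\item If $\mathcal G$ is a constructible sheaf on $\mathbb A^n$, then $H_c^i(\mathbb A^n,\mathcal G\otimes\mathcal L_\psi(\mathbf h\cdot\mathbf a))=0$ for all $i>n$ and all $\mathbf h$ in a dense open set. This holds because the Fourier transform preserves semiperversity~\cite[Section 2.1]{KL}.
\item An exponential sum of a polynomial over an affine variety is the alternating sum of the traces of Frobenius on the groups $H^i_c$. The eigenvalues on $H_c^i$ have modulus at most $p^{i/2}$~\cite{Del}. The total dimension of these groups is bounded in terms of the number of variables, the number of equations and the degrees~\cite[Theorem 12]{Katz01}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{le:trace}]
By the Chinese remainder theorem, $E_{j,h}$ is a tensor product of operators of the same form modulo the primes $p\mid q$, so the trace factors. Each local trace is trivially at most $p$. It remains to bound it by $C_n$ when $p\nmid2\Delta(\mathbf j,\mathbf h)$. Rescaling $a$ and $h$, we may take $\gamma=1$.

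Write $\ell_i(z)=1/(z-j_i)$, with indices modulo $n$. The local trace is $p^{-n}$ times
\begin{equation}\label{eq:bigsum}
\sum_{\mathbf a\in(\mathbb F_p^\times)^n}\ \sum_{\substack{\mathbf z\in\PP^1(\mathbb F_p)^n\\z_i\neq j_i,j_{i+1}}}\psi\Big(\sum_{i=1}^n\Big(h_ia_i+\frac{\ell_i(z_{i-1})-\ell_i(z_i)}{a_i}\Big)\Big).
\end{equation}
This is a sum over a torus of dimension $2n$, with a phase of bounded degree. Let $H^i_{\mathbf h}$ be its cohomology groups. By (F4), it suffices to show that $H^i_{\mathbf h}=0$ for all $i>2n$ and all $\mathbf h\in S\coloneqq\Gm^n$.

First integrate over $\mathbf z$. For fixed $\mathbf a$, the phase is a sum of functions of the separate variables $z_i$, each with a simple pole at $j_i$ and at $j_{i+1}$. Each variable thus has cohomology only in degree $1$. By the K\"unneth formula we obtain a single sheaf in the variables $\mathbf a$, placed in degree $n$. Extending it by zero to $\mathbb A^n$ and using (F3), we get the required vanishing for generic $\mathbf h$. So it is enough to show that the $H^i_{\mathbf h}$ are the stalks of lisse sheaves on $S$.

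For this we integrate over $\mathbf a$ first. By (F1), we obtain the sheaf $\mathcal F=\bigotimes_i\mathcal F_i$ on $(\PP^1)^n\times S$, placed in degree $n$, where
\[
\mathcal F_i=\mathcal K\big(h_i\ell_i(z_{i-1})-h_i\ell_i(z_i)\big)
\]
is extended by zero across $z_{i-1}=j_i$ and $z_i=j_i$. By (F2), we need only show that $\mathcal F$ is locally acyclic over $S$ at every geometric point $(\mathbf z^0,\mathbf h^0)$.

We make a change of coordinates over $S$. If $z^0_k=j_i$ for some $i$, which is then unique, define $z_k'$ by $\ell_i(z_k')=h_i\ell_i(z_k)$. Otherwise put $z_k'=z_k$. We claim that, on the strict henselization at our point, each $\mathcal F_i$ is an iterated extension of sheaves that depend only on $\mathbf z'$. There are four cases.

\emph{Case 1: $z^0_{i-1}=z_i^0=j_i$.} Then $\mathcal F_i=\mathcal K(\ell_i(z'_{i-1})-\ell_i(z'_i))$.

\emph{Case 2: exactly one of $z^0_{i-1},z^0_i$ equals $j_i$.} Then $\mathcal F_i=\mathcal K(x+\phi)$, where $x$ is $\ell_i(z'_{i-1})$ or $-\ell_i(z'_i)$ and has a pole, while $\phi$ is regular. The double covers $t^2=x$ and $t_1^2=x+\phi$ are identified by $t_1=t\sqrt{1+\phi/x}$. On the cover, $t_1/t$ is a unit and $t_1-t=\phi/(t+t_1)$ is regular. So the description of $\mathcal K$ near $\infty$ shows that $\mathcal F_i$ is locally isomorphic to $\mathcal K(x)$.

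\emph{Case 3: $z^0_{i-1}\neq z_i^0$, and neither equals $j_i$.} Then $\mathcal F_i$ is lisse near our point, and so is constant on the henselization.

\emph{Case 4: $z^0_{i-1}=z_i^0\neq j_i$.} The argument of $\mathcal K$ is a local equation of the divisor $z_{i-1}=z_i$. Both coordinates were changed in the same way, so this is the divisor $z'_{i-1}=z'_i$. Since $\mathcal K$ is unipotent at $0$, the sheaf $\mathcal F_i$ is an iterated extension of constant sheaves on this divisor and on its complement.

This proves the claim, and the same property follows for the tensor product $\mathcal F$. Local acyclicity can be checked on strict henselizations and is preserved under extensions. So (F2) completes the proof.
\end{proof}

\section{From traces to operator norms}

We keep the notation of Section~\ref{se:trace}. For an even integer $n$ and an integer $K\geq2$, put
\[
\kappa(q)=K^{-2n}\sum_{\mathbf j,\mathbf h}(q,\Delta(\mathbf j,\mathbf h)),
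\]
where the $j_i$ are distinct, the $h_i$ are non-zero, and all lie in $(-K,K)$. This definition makes sense for every $q\in\mathbb N$.

\begin{lemma}\label{le:proj}
Let $q\leq K^{n/4}$ be squarefree with $\kappa(q)\leq K^{1/2}$, and let $A\leq q/(2K^2)$. Then every $F\in\ell^2(\PP_q)$ satisfies
\[
\sum_{1\leq j\leq K^2}\ \sum_{\substack{1\leq a\leq A\\(a,q)=1}}|\langle F,v_{j,a}\rangle|^2\ll_nK^{2-1/(10n)}\|F\|^2.
\]
\end{lemma}

The traces only show that a related operator has few large eigenvalues. As in the method of Sarnak and Xue~\cite{SX}, we then show that one large eigenvalue would force many. Here the multiplicity comes from dilations.

\begin{proof}
We may assume that $K$ is large. Let
\[
\Phi(x)=K^{-2}\Big|\sum_{1\leq h\leq K}e(hx)\Big|^2=\sum_{|h|<K}\frac{K-|h|}{K^2}e(hx).
\]
Then $0\leq\Phi\leq1$, and $\Phi(x)\gg1$ for $|x|\leq1/(2K)$. Define
\[
D_j=\sums_{a\bmod q}\Big(\Phi(a/q)-\frac1K\Big)v_{j,a}v_{j,a}^*=\sum_{0<|h|<K}\frac{K-|h|}{K^2}E_{j,h},\qquad\mathcal D=\E_{|j|<K}D_j.
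\]
Since $\#\PP_q\leq q^2\leq K^{n/2}$, Lemmas~\ref{le:pisier} and~\ref{le:trace} give
\begin{equation}\label{eq:schatten}
\|\mathcal D\|_n^n\la\kappa(q)+1\ll K^{1/2}.
\end{equation}

Let $P_j$ be the orthogonal projection onto the span of the $v_{j,a}$ with $1\leq a\leq A$. Suppose that $\|F\|=1$, and put $\lambda=\E_{1\leq j\leq K^2}\|P_jF\|^2$. Let $k$ run over the primes in $(K/2,K]$ that do not divide $q$; there are $\gg K/\log K$ of them. For $1\leq j\leq K$, the integers $j_0+kj$ with $|j_0|\leq K^2$ cover $[1,K^2]$. Hence $\E_{j_0,k,j}\langle P_{j_0+kj}F,F\rangle\gg\lambda$, and the Cauchy--Schwarz inequality gives
\[
\E_{j_0,k}\,\E_{1\leq j,j'\leq K}\langle P_{j_0+kj}F,P_{j_0+kj'}F\rangle\gg\lambda^2.
\]
We take $j_1=j_0+kj'$ and $j-j'$ as new variables. It follows that for some $j_1$ the vector $G=P_{j_1}F$ satisfies $\E_k\E_{|j|<K}\|P_{j_1+kj}G\|\gg\lambda^2$. Thus
\begin{equation}\label{eq:lambda4}
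\E_k\E_{|j|<K}\|P_{j_1+kj}G\|^2\gg\lambda^4.
\end{equation}

Put $G_k(z)=G(j_1+kz)$. The map $z\mapsto j_1+kz$ permutes $\PP_q$, and
\[
v_{j_1+kj,a}(j_1+kz)=v_{j,ak}(z).
\]
Since $ak\leq q/(2K)$ for $a\leq A$, we deduce that
\[
\|P_{j_1+kj}G\|^2=\sum_{a\leq A}|\langle G_k,v_{j,ak}\rangle|^2\ll\langle D_jG_k,G_k\rangle+\frac1K.
\]
With $\rho=\E_kG_kG_k^*$, the bound~\eqref{eq:lambda4} now gives $\lambda^4\ll|\tr(\rho\mathcal D)|+1/K$.

The operator $\rho$ is positive and has trace at most $1$. The vector $G_k$ lies in the span of the $v_{0,ak}$ with $a\leq A$, and a positive integer less than $q$ is divisible by $O_n(1)$ of the primes $k$. Hence $\|\rho\|_\infty\ll(\log K)/K$. By H\"older's inequality and~\eqref{eq:schatten},
\[
|\tr(\rho\mathcal D)|\leq\|\rho\|_1^{1-1/n}\|\rho\|_\infty^{1/n}\|\mathcal D\|_n\la K^{-1/(2n)}.
\]
So $\lambda\la K^{-1/(8n)}$, which is enough.
\end{proof}

\section{From operator norms to a large sieve --- proof of Lemma~\ref{le:sieve}}

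Write $\hat\alpha(\theta)=\sum_u\alpha(u)e(\pm u\theta)$. Opening the Kloosterman sum gives
\begin{equation}\label{eq:open}
\sum_u\alpha(u)S(1,\pm\overline au;q)=\sums_{y\bmod q}\hat\alpha(y/q)e_q(\overline{ay}).
\end{equation}
By orthogonality, we have the trivial bound
\begin{equation}\label{eq:trivial}
\sums_{a\bmod q}\Big|\sum_u\alpha(u)S(1,\pm\overline au;q')\Big|^2\leq q\sums_{y\bmod q'}|\hat\alpha(y/q')|^2\qquad\text{for }q'\mid q.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{le:sieve}]
Let $n\geq4/\eta$ be even, and put $c=1/(10n)$. Let $\mathcal B$ consist of the $q$ for which $\kappa(q)>K^{1/2}$ or the powerful part of $q$ exceeds $K$. The divisor bound gives $\sum_{q\leq V}\kappa(q)\la V$. Also $O(VK^{-1/2})$ integers up to $V$ have powerful part greater than $K$. So $\mathcal B$ is as sparse as required.

Let $q\notin\mathcal B$, and normalize $\|\alpha\|_2=1$. There are $O_\eta(1)$ primes $r\sim R$ dividing $q$. By~\eqref{eq:trivial} and the classical large sieve, each contributes $\ll qR(qR+qR^2/K^4)$, which is acceptable. From now on $r\nmid q$.

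We use~\eqref{eq:open} with modulus $qr$ and write $y=rz+b$, with $z$ modulo $q$ and $1\leq b<r$. Then $e_{qr}(\overline{ay})=e_q(\overline{ary})e_r(\overline{aqb})$. By positivity we may let the residue of $\overline a$ modulo $r$ run freely, and then apply orthogonality. The sum in the lemma is therefore at most $2R\sum_{r,b}\mathcal Q_{r,b}(F_{b/r})$, where
\[
F_\nu(z)=\hat\alpha\Big(\frac{z+\nu}q\Big),\qquad
\mathcal Q_{r,b}(F)=\sum_{\substack{a\leq q/K^6\\(a,q)=1}}\Big|\sum_{\substack{z\bmod q\\(rz+b,q)=1}}F(z)e_q\big(\overline{ar(rz+b)}\big)\Big|^2.
\]
We claim that for every interval $I$ of length $\theta=K^4/R^2$, and every function $F$ on $\Z/q\Z$,
\begin{equation}\label{eq:cell}
\sum_{b/r\in I}\mathcal Q_{r,b}(F)\ll qK^{4-c}\|F\|^2.
\end{equation}
This implies the lemma. Indeed, for $b/r\in I$ the Sobolev inequality gives
\[
\mathcal Q_{r,b}(F_{b/r})\ll\theta^{-1}\int_I\big(\mathcal Q_{r,b}(F_\nu)+\theta^2\mathcal Q_{r,b}(\partial_\nu F_\nu)\big)\d\nu.
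\]
As $\alpha$ is supported on $u\leq q/\theta$, Parseval's identity gives $\int_0^2(\|F_\nu\|^2+\theta^2\|\partial_\nu F_\nu\|^2)\d\nu\ll q$. Summing over intervals $I$ that cover $[0,1]$, we obtain the bound $R\cdot qK^{4-c}\cdot q/\theta=K^{-c}q^2R^3$.

To prove~\eqref{eq:cell}, we cover the pairs $(r,b)$ by progressions. Fix $\nu_0\in I$. By Dirichlet's theorem, there are coprime $r_0,b_0$ with $1\leq r_0\leq R/K^2$ and $|r_0\nu_0-b_0|\leq K^2/R$. Our pairs are primitive and satisfy $r>r_0$ and $|r\nu_0-b|\leq2K^4/R$. So $d=r_0b-rb_0$ satisfies $0<|d|\leq4K^2$. Partition $\Z^2$ into blocks
\[
\{(r_1,b_1)+j(r_0,b_0)\colon1\leq j\leq K^2\}.
\]
The blocks that contain one of our pairs lie in the parallelogram $|r|\leq3R$, $|r\nu_0-b|\leq3K^4/R$. If there is such a block, the parallelogram contains two independent lattice points, so its number of lattice points is $O(K^4)$, the order of its area. Hence there are $O(K^2)$ such blocks. It suffices to show that each contributes $O(qK^{2-c}\|F\|^2)$.

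The determinant $d$ is constant on a block. Write $q=q_1q_2$, where $q_1$ is the product of the primes $p\,\|\,q$ with $p\nmid d$. Then $q_2\leq4K^3$, so $q/K^6\leq q_1/(2K^2)$. Also $\kappa(q_1)\leq\kappa(q)$. Letting the residue of $\overline a$ modulo $q_2$ run freely, as before, gives
\begin{equation}\label{eq:Qsplit}
\mathcal Q_{r,b}(F)\leq q_2\sum_{z_2\bmod q_2}\ \sum_{\substack{a\leq q/K^6\\(a,q_1)=1}}\Big|\sum_{\substack{z\bmod q_1\\(rz+b,q_1)=1}}F(z,z_2)e_{q_1}\big(\overline{aq_2r(rz+b)}\big)\Big|^2.
\end{equation}
Extend $F(\cdot,z_2)$ by zero to $\PP_{q_1}$. Since $d$ is a unit modulo $q_1$, the substitution $\zeta=-(r_1z+b_1)/(r_0z+b_0)$ permutes $\PP_{q_1}$. Let $\tilde F_{z_2}(\zeta)=F(z,z_2)$. For the $j$th point $(r,b)$ of the block,
\[
\zeta-j=-\frac{rz+b}{r_0z+b_0},\qquad\text{and hence}\qquad\frac1{r(rz+b)}=\frac{r_0}{dr}+\frac1{d(\zeta-j)}.
\]
So the innermost sum in~\eqref{eq:Qsplit} has modulus $q_1^{1/2}|\langle\tilde F_{z_2},v_{j,a}\rangle|$, where $v_{j,a}$ is formed with modulus $q_1$ and $\gamma=-\overline{dq_2}$. Lemma~\ref{le:proj} now bounds the contribution of the block by $O(qK^{2-c}\|F\|^2)$.
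\end{proof}

\section{Denominators with a small prime factor --- proof of Lemma~\ref{le:cover}}

\begin{proof}[Proof of Lemma~\ref{le:cover}]
Let $P$ be the number of primes $r\sim R$, and let $W\asymp L^2$ be the number of coprime pairs $k,l\sim L$. As $R>4L^2$, the residues $-l\overline k$ are distinct units modulo each such $r$. Call their set $\Omega_r$, and put
\[
\phi_r(q_1,q_2)=1-\frac{r-1}W\mathbf 1_{q_1\overline{q_2}\in\Omega_r}
\]
if $r\nmid q_1q_2$, and $\phi_r(q_1,q_2)=0$ otherwise. Call a pair \emph{exceptional} if $\sum_r\phi_r\geq P/2$. Only $O(1)$ of the primes $r$ divide $q_1q_2$. So a pair that is not exceptional has $q_1\overline{q_2}\in\Omega_r$ for $\gg PW/R\gg L^2/\log X$ primes $r$, as required.

It remains to bound the number $E$ of exceptional pairs. We have $\phi_r\ll K^5$, so $\sum_r|\phi_r|^i\ll(P^{1/2}K^5)^i$ for $i\geq2$, where $P^{1/2}K^5=o(P)$. Let $d$ run over the products of $m$ distinct primes $r$, and put $\phi_d=\prod_{r\mid d}\phi_r$. Newton's identities show that $\sum_d\phi_d\gg P^m$ at every exceptional pair.

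On the other hand, $\phi_r$ has mean zero and mean square $O(K^5)$ as a function of $q_1\overline{q_2}\in(\Z/r\Z)^\times$. Hence
\[
\phi_d(q_1,q_2)=\sums_{\chi\bmod d}c_\chi\chi(q_1)\overline\chi(q_2)\qquad\text{with}\qquad\sums_{\chi\bmod d}|c_\chi|^2\ll K^{5m}.
\]
We sum over $d\ll X^{1/2}$ and over the exceptional pairs. The Cauchy--Schwarz inequality and Lemma~\ref{le:young} give $EP^m\la(P^mK^{5m}XE)^{1/2}$. Thus $E\la X(K^5/R)^m\ll X^{5/8}$.
\end{proof}

\section{From the large sieve to three zeta sums --- proof of Theorem~\ref{th:three}}

Let the three lengths be $M_1\geq M_2\geq M_3$. For suitable weights $w_i$ we have
\[
|Z_1(t)Z_2(t)Z_3(t)|=\frac1X\Big|\sum_nf(n)n^{it}\Big|,\qquad f(n)=\sum_{m_1m_2m_3=n}\ \prod_{i=1}^3w_i(m_i/M_i).
\]
Write $\hat f_t(\xi)=\sum_nf(n)n^{it}e(n\xi)$ and $\hat f=\hat f_0$. We need the following form of the Voronoi formula for the ternary divisor function.

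\begin{lemma}\label{le:voronoi}
Let $\eps>0$ and $1\leq C\leq X$, and put $U=C^3X^{3\eps-1}$. There are a probability measure $\mu$ on a space of parameters $s$, and sequences $\alpha_{D,s}$ supported on $[1,U/D^2]$ with $\|\alpha_{D,s}\|_2\leq1$, such that
\begin{equation}\label{eq:voronoi}
|\hat f_t(a/q)|^2\la\frac{X^2}{q^2(1+|t|)^2}+\frac Xq\sum_{D\mid q}\int\Big|\sum_u\alpha_{D,s}(u)u^{-it}S(1,\pm\overline au;q/D)\Big|^2\d\mu(s)
\end{equation}
whenever $(a,q)=1$ and $q(1+|t|)\leq C$. The sign depends only on $s$.
\end{lemma}

\begin{proof}
Let $W_i(y)=\int w_i(x)x^{it}e(-xy)\d x$. Poisson summation in the three variables gives
\[
\hat f_t(a/q)=\frac{X^{1+it}}{q^3}\sum_{\mathbf u\in\Z^3}G(\mathbf u)\prod_iW_i\Big(\frac{u_iM_i}q\Big),\qquad G(\mathbf u)=\sum_{\mathbf x\bmod q}e_q(ax_1x_2x_3+\mathbf u\cdot\mathbf x).
\]

We treat the terms with $u_1u_2u_3=0$ by inclusion--exclusion. Consider those with $u_i=0$ for all $i$ in a given non-empty set $I$, and undo the Poisson summation in the other variables. The result is the original sum with each $m_i$, $i\in I$, replaced by an average over all residues modulo $q$, multiplied by $M_iW_i(0)\ll M_i/(1+|t|)$. One such average detects that $q$ divides the product of the other two variables. This holds for a proportion $\la1/q$ of their values. So these terms are $\la X/(q(1+|t|))$.

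In the remaining terms we may truncate to $|u_i|\leq CX^\eps/M_i$, with a negligible error. To evaluate $G$, we sum over $x_3$ and split according to $d=(x_2,q)$. This gives
\[
G(\mathbf u)=q\sum_{d\mid(u_1,u_3,q)}d\,S(u_2,-\overline au_1u_3/d^2;q/d).
\]
Selberg's identity $S(m,n;q)=\sum_{e\mid(m,n,q)}eS(1,mn/e^2;q/e)$ turns this into
\[
G(\mathbf u)=q\sum_{D\mid q}D\rho_D(\mathbf u)S(1,-\overline au_1u_2u_3/D^2;q/D).
\]
Here $\rho_D(\mathbf u)$ counts the factorizations $D=de$ with $d\mid(u_1,u_3)$ and $e\mid(u_2,u_1u_3/d^2)$. It does not depend on $a$ or $q$, and it vanishes unless $D^2\mid u_1u_2u_3$.

Finally, write $w_i(x)=\int\tilde w_i(s_i)x^{-1/2+is_i}\d s_i$. Then, for $\pm y>0$,
\[
W_i(y)=\int\tilde w_i(s_i)\gamma_\pm(s_i+t)|y|^{-1/2-i(s_i+t)}\d s_i,\qquad\gamma_\pm(\tau)=\frac{\Gamma(1/2+i\tau)}{(\pm2\pi i)^{1/2+i\tau}},
\]
and $|\gamma_\pm|\leq1$. Let $s$ consist of $s_1,s_2,s_3$ and the signs of the $u_i$, and let $\mu$ have density proportional to $\prod_i|\tilde w_i(s_i)|$. We group the terms with $|u_1u_2u_3|=D^2u$. The prefactor becomes $(X/q)^{1/2}$, and the coefficient of $u^{-it}S(1,\pm\overline au;q/D)$ is a bounded factor independent of $u$ times
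\[
u^{-1/2}\sum_{\substack{u_1u_2u_3=D^2u\\1\leq u_i\leq CX^\eps/M_i}}\rho_D(\mathbf u)\prod_iu_i^{-is_i}.
\]
This sequence has $\ell^2$ norm $\la1$. Normalizing it and using the Cauchy--Schwarz inequality gives~\eqref{eq:voronoi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:three}]
If $T\leq X^{3/5}$, then Lemma~\ref{le:pointwise}(iii) for $Z_1$ and $Z_2$ bounds the integral by $\la T/(M_1M_2)\leq X^{-1/15}$. So we may assume that $H\coloneqq X/T$ lies in $[X^\eps,X^{2/5}]$. By~\eqref{eq:MtoA}, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_{\xi\asymp1/H}|\hat f(\xi)|^2\d\xi\ll X^{1-\delta}.
\end{equation}
Take $K,R,L$ as in~\eqref{eq:param}, with $m$ so large that $K^{30}\leq H$. Let $c$ and $\mathcal B$ be given by Lemma~\ref{le:sieve} with $\eta=1/(41m)$. Put $Y=K^{c/10}$ and $Q=4LX^{1/2}$. We apply Lemmas~\ref{le:transfer} and~\ref{le:voronoi} with an arbitrarily small value of their parameter $\eps$.

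For each $\xi$, choose a reduced fraction $a_1/q_1$ with $q_1\leq X^{1/2}$ and $|q_1\xi-a_1|\leq X^{-1/2}$. Then $a_1/q_1\asymp1/H$. Define $a_2$ and $q_2$ by $a_2q_1-a_1q_2=1$ and $1\leq q_2\leq q_1$. We split the integral into three parts.

\medskip
\textbf{Case 1: $q_1\leq X^{1/2}/Y$.} Write $q=q_1$. We apply~\eqref{eq:AtoM} around each $a_1/q$ with $B=X^{1/2}/q$, and then Lemma~\ref{le:voronoi}, in which $C,U\la X^{1/2}$. There are $O(q/H)$ numerators for each $q$, so the first term of~\eqref{eq:voronoi} contributes $\la X/H$ in total.

For the second term, fix $q,D,s$ and put $q'=q/D$. By~\eqref{eq:trivial} and orthogonality, its contribution is
\[
\la q'\sum_{b\bmod q'}\int_{|t|\leq C/q}\Big|\sum_{u\equiv b\ (q')}\alpha_{D,s}(u)u^{-it}\Big|^2\d t\ll q'\Big(\frac Cq+\frac U{q'}\Big)\la X^{1/2}.
\]
Here we used the mean value theorem for frequencies $\log u$ that are $\gg q'/U$ apart. Summing over $q$, we see that this case contributes $\la X/H+X/Y$.

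\medskip
\textbf{Case 2: $q_1>X^{1/2}/Y$, and $(q_1,q_2)$ is an exception in Lemma~\ref{le:cover}.} The pair $(q_1,q_2)$ determines $a_1$, so these $\xi$ have measure $\la YX^{-3/8}$. The standard estimate for type I sums~\cite[Chapter 13]{IK} gives
\[
\hat f(\xi)\la\sum_{n\ll X/M_1}\min\Big(\frac Xn,\frac1{\|n\xi\|}\Big)\la\frac X{q_1}+\frac X{M_1}+q_1\ll X^{2/3}.
\]
So this case contributes $\la YX^{23/24}$.

\medskip
\textbf{Case 3: the remaining $\xi$.} For each triple $(k,l,r)$ from Lemma~\ref{le:cover}, put $a=ka_1+la_2$ and $q=kq_1+lq_2$. Since $|q_2\xi-a_2|\leq2YX^{-1/2}$, we have
\begin{equation}\label{eq:triples}
r\mid q,\qquad(a,q)=1,\qquad\frac Q{4Y}\leq q\leq Q,\qquad1\leq a\ll\frac qH,
\end{equation}
and $|\xi-a/q|\leq6Y^2/X$. Distinct triples $(k,l,r)$ give distinct triples $(r,q,a)$. Hence, by~\eqref{eq:AtoM}, this case contributes
\[
\la\frac1{L^2X}\int_{|t|\la Y^2}\sum_{r,q,a}|\hat f_t(a/q)|^2\d t+1,
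\]
where the sum is over primes $r\sim R$ and $q,a$ satisfying~\eqref{eq:triples}. We apply Lemma~\ref{le:voronoi} with $C\la QY^2$. Then $U\la QL^2Y^6=QRY^6/K^5$, so that
\begin{equation}\label{eq:U}
U\leq\frac{QR}{8YK^4}.
\end{equation}
The first term of~\eqref{eq:voronoi} again contributes $\la X/H$. We claim that
\begin{equation}\label{eq:claim}
\sum_{r,q,a}\ \sum_{D\mid q}\Big|\sum_{u\leq U/D^2}\alpha_D(u)S(1,\pm\overline au;q/D)\Big|^2\la Q^3K^{-c}
\end{equation}
for any sequences with $\|\alpha_D\|_2\leq1$. Given this, the second term of~\eqref{eq:voronoi} contributes
\[
\la\frac{Y^2}{L^2X}\cdot\frac{XY}Q\cdot Q^3K^{-c}\ll XY^3K^{-c}\leq\frac XY,
\]
and~\eqref{eq:goal} follows.

It remains to prove~\eqref{eq:claim}. If $r\mid D$, then $D>R$. By~\eqref{eq:trivial},~\eqref{eq:U} and the classical large sieve for the single modulus $q'=q/D$, these terms contribute
\[
\la\sum_{D>R}\ \sum_{q'\leq Q/D}Q\Big(q'+\frac U{D^2}\Big)\ll\frac{Q^3}R.
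\]
In the other terms $q=Dq_0r$, with $Q/(8YRD)\leq q_0\leq Q/(RD)$. For fixed $D$ and $q_0$, the reduced fractions $y/(q_0r)$ are at least $1/(4q_0R^2)$ apart. So~\eqref{eq:trivial} and the classical large sieve bound the sum over $r$ and $a$ by
\[
\ll Q\Big(q_0R^2+\frac U{D^2}\Big)\ll\frac{Q^2R}D.
\]
Hence the terms with $D>K$ or $q_0\in\mathcal B$ contribute $O(Q^3K^{-c})$.

Finally let $D\leq K$ and $q_0\notin\mathcal B$. By~\eqref{eq:U} we have $U/D^2\leq q_0R^2/K^4$. Also $a\ll QK^{-30}$ and $q_0\geq Q/(8YK^{21})$, so $a\leq q_0/K^6$. Thus Lemma~\ref{le:sieve} applies, and these terms contribute
\[
\ll\sum_{D\leq K}\ \sum_{q_0\leq Q/(RD)}K^{-c}q_0^2R^3\ll Q^3K^{-c}.
\]
This proves~\eqref{eq:claim}, and with it Theorem~\ref{th:three}.
\end{proof}

\end{document}
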